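\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hS}{\widehat{\Sigma}}
\newcommand{\hE}{\widehat{E}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{method*}{Method}

\begin{document}
\title{A Sampling Path-Following Algorithm for\\ Sums and Maxima of Convex Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, how many subgradients are needed to minimize the sum or the maximum of $m$ nonsmooth convex functions of $n$ variables to high accuracy, when $m$ exceeds a fixed power of $n$. Cutting-plane methods use $O(mn\log(1/\eps))$. By joining random sampling and largest-residual selection to a central path, we obtain an algorithm that uses $\widetilde O(m\sqrt n\log(1/\eps))$. We prove a matching lower bound for all randomized algorithms.
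\end{abstract}

\section{Introduction}

We study the two problems
\[
\text{(Sum)}\quad \min_{x\in B}\ \frac1m\sum_{i=1}^m f_i(x),
\qquad\qquad
\text{(Max)}\quad \min_{x\in B}\ \max_{1\le i\le m} f_i(x).
\]
Here $f_1,\dots,f_m:\R^n\to\R$ are convex and $1$-Lipschitz, $B$ is the Euclidean unit ball, and $m,n\ge2$. An \emph{oracle call} $(i,x)$ returns $f_i(x)$ and a subgradient $g_i(x)\in\partial f_i(x)$, where the maps $g_i$ are part of the instance. For $0<\eps\le1/2$, an \emph{$\eps$-solution} is a point of $B$ whose value is within $\eps$ of the minimum. The first problem is empirical risk minimization, and the second contains convex feasibility with $m$ constraints. We ask how many calls an $\eps$-solution costs when $m\gg n$ and $\eps$ is small. Two families of methods bear on this question, and we describe them first.

\medskip
{\bfseries Cutting-plane methods.} A pass over all $m$ functions gives one subgradient of the objective. The center of gravity method \cite{NY}, which can be implemented by random walks \cite{BV}, therefore gives the following.

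\begin{proposition}\label{prop:cut}
For either problem, an $\eps$-solution can be found with $O(mn\log(1/\eps))$ oracle calls.
\end{proposition}

For a single function and small $\eps$ this is optimal \cite{NY}. Dong, Jiang, Lee, Padmanabhan and Ye \cite{DJLPY} record it as the best bound for (Sum) that is free of condition numbers. They replace $mn$ by about $\sum_i n_i$ when $f_i$ depends on only $n_i$ coordinates, which is no gain when every function depends on every coordinate. For explicitly given linear programs, Lee and Sidford \cite{LS} need only about $\sqrt n$ iterations per bit of accuracy. Their barrier is built from the rows of the constraint matrix, however, and a few subgradients of a general convex function supply no such description.

\medskip
{\bfseries Sampling methods.} The second family looks at only a few functions in most steps. For linear inequalities, the Sampling Kaczmarz-Motzkin (SKM) method of De Loera, Haddock and Needell \cite{DHN} draws $\beta$ constraints at random and acts on the one with the largest residual. Its analysis rests on the fact that the largest residual in a sample ranks high among all the residuals. Its rate depends on a Hoffman constant. For general convex functions, sampling methods have rates polynomial in $1/\eps$, and these are well understood when the dimension is unrestricted.

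\begin{proposition}[\cite{CJJS,ACJJS}]\label{prop:ball}
Problem (Max) can be solved with $\widetilde O(m\eps^{-2/3}+\eps^{-2})$ oracle calls. In sufficiently high dimension this is optimal up to logarithmic factors.
\end{proposition}

Woodworth and Srebro \cite{WS} proved the corresponding result for (Sum) when proximal oracles are also allowed. These lower bounds need many dimensions. The instances of \cite{CJJS} force $K$ passes in dimension of order at least $K^3$, so they force at most about $mn^{1/3}$ calls.

Thus one family pays the product $mn$ and the other pays a power of $1/\eps$. To our knowledge it has remained open whether any method with logarithmic dependence on $\eps$ can avoid the product, and what the right power of $n$ is. We show that the power is $1/2$.

\subsection{Our contribution: the sampling path-following method}

Our method resembles that of \cite{DHN} in drawing a sample and acting on its largest residuals. Our residuals measure how badly a function violates its own linearization. Given a scale $\theta>0$ and an anchor $w\in\R^n$, put
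\begin{equation}\label{eq:res}
e_i(x)=\theta\big(f_i(x)-f_i(w)-g_i(w)^T(x-w)\big).
\end{equation}
This function is convex, nonnegative and $2\theta$-Lipschitz. We sample both points and functions. The largest value of $e_i$ over a few random points bounds $e_i$ on a whole ellipsoid. Those points come from a distribution defined by a random sample of the functions, and this forces all but a few of the $m$ residuals to be small. We then treat the largest residuals exactly and the rest by uniform sampling.

For a convex Lipschitz function $V$, let $\nu_V$ be the probability measure on $B$ with density proportional to $e^{-V}$. Let $z_V$ be its mean and $\Sigma_V$ its covariance. For a positive definite $\Sigma$, write $\|x\|_\Sigma=(x^T\Sigma^{-1}x)^{1/2}$ and $\|u\|_\Sigma^*=(u^T\Sigma u)^{1/2}$. Set
\[
\eta=10^{-4},\qquad h=\eta/\sqrt{n+1},\qquad L=\log(mn/\eps).
\]
The parameters $p,\beta,q,s$ and a fine grid $\Gamma\subset B$ are fixed in Section \ref{sec:upper}.

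\begin{method*}[Sampling path-following, for (Sum)]
Put each index into a set $R$ independently with probability $p$. Let $G=\sum_{i\in R}f_i$ and $H=\sum_{i\notin R}f_i$. Start from $\theta=1/(100m)$ and $\lambda=0\in\R^n$, and perform rounds as follows.
\begin{enumerate}
\item Let $V(x)=\theta G(x)-\lambda^Tx$. From samples of $\nu_V$, compute estimates $w\in\Gamma$ of $z_V$ and $\hS$ of $\Sigma_V$.
\item Draw fresh points $X_1,\dots,X_\beta$ from $\nu_V$. Give each index $i$ the score $\max_{j\le\beta}e_i(X_j)$. Let $S$ consist of the $q$ indices outside $R$ with the highest scores, or all of them if there are fewer.
\item Draw $I_1,\dots,I_s$ independently and uniformly from $\{1,\dots,m\}$, and form the convex model
\[
M(x)=\theta\sum_{i\notin R}\big(f_i(w)+g_i(w)^T(x-w)\big)+\sum_{i\in S}e_i(x)+\frac ms\sum_{j:\,I_j\notin R\cup S}e_{I_j}(x).
\]
\item Find a point $\hat x$ that minimizes $M(x)+\lambda^Tx+\frac12\|x-w\|_{\hS}^2$ over $\hE=\{x:\|x-w\|_{\hS}\le1/20\}$, up to additive error $\eta^2$.
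\item If $\theta\ge5n/(m\eps)$, return $\hat x$. Otherwise replace $(\theta,\lambda)$ by $(1+h)\big(\theta,\ \lambda+\hS^{-1}(\hat x-w)\big)$.
\end{enumerate}
\end{method*}

\noindent{\bf Remark:} only Step 2 queries all $m$ functions, and it queries each of them $\beta+1$ times. The other steps reuse those answers and query only $R$, $S$ and $I_1,\dots,I_s$.

\begin{theorem}\label{thm:upper}
For each of (Sum) and (Max) there is a randomized algorithm that returns an $\eps$-solution with probability at least $2/3$, using
\[
O\big(m\sqrt n\,L\log(mnL)\big)+(nL)^{O(1)}
\]
oracle calls and $(mnL)^{O(1)}$ arithmetic operations.
\end{theorem}

Our second result shows that the factor $\sqrt n$ is necessary. In particular, no algorithm uses only $(m+n^{O(1)})L^{O(1)}$ calls.

\begin{theorem}\label{thm:lower}
There is an absolute constant $c>0$ with the following property. Let $\ell=\log(mn)$, and suppose $n\ge192\,\ell$ and $\eps\le(mn)^{-2}$. Any randomized algorithm for (Sum) or for (Max) that returns an $\eps$-solution with probability at least $2/3$ on every instance makes, in the worst case, at least
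\[
c\,m\,\min\Big\{\sqrt{n/\ell}\,\log(1/\eps),\ n/\ell\Big\}
\]
oracle calls.
\end{theorem}

Suppose in addition that $\log(1/\eps)\le\sqrt{n/\ell}$ and $m\ge n^C$, for a suitable absolute constant $C$. Then the two bounds differ by a factor $O(\ell^{3/2})$, and both problems have oracle complexity
\[
\widetilde\Theta\big(m\sqrt n\,\log(1/\eps)\big),
\]
where the tilde hides only powers of $\log(mn)$.

Several ingredients come from earlier work. Clarkson \cite{Cl} showed that a random sample of constraints leaves few violators, which can then be handled exactly. The measures $\nu_V$ are those of simulated annealing \cite{KV} and of the entropic barrier \cite{BE,AH}, and log-concave sampling was used to weigh summands in \cite{JLLS}. Step 3 uses the control variates of \cite{JZ}, and Step 4 is a proximal path-following step in the sense of \cite{TKC}. Spending one pass on each local model is the strategy of \cite{CJJS}. What we add is the splitting in which the sample $R$ alone determines the barrier, while the remaining functions enter only through the proximal step. The lower bound combines a hidden chain spread over random indices \cite{Ne,CJJS} with a variant of the wall function of \cite{BJLLS}.

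\section{Proof of Theorem \ref{thm:upper}}\label{sec:upper}

We show that one pass yields an accurate local model, and that an accurate model lets us multiply $\theta$ by $1+h$. We use the following published results.

\begin{enumerate}
\item[(F1)] A real log-concave random variable $Y$ with mean $0$ and variance $1$ has density at most $1$, and satisfies $\Prob(Y\ge0)\ge1/e$ and $\E Y^4=O(1)$ \cite[Section 5]{LV07}. It also satisfies $|\E Y^3|\le2$ \cite{BE}.
\item[(F2)] If $X\sim\nu_V$, then $\E V(X)\le\min_BV+n$ and $\operatorname{Var}V(X)\le n$ \cite{FMW}.
\item[(F3)] Let $\Psi$ be smooth with positive definite Hessian on an open convex set, and suppose that $|D^3\Psi[a,a,a]|\le2(D^2\Psi[a,a])^{3/2}$ there for all $a$. If $x$ and $x+b$ lie in the set and $b^T\nabla^2\Psi(x)b\le\rho^2$ with $0\le\rho<1$, then $(1-\rho)^2\nabla^2\Psi(x)\preceq\nabla^2\Psi(x+b)\preceq(1-\rho)^{-2}\nabla^2\Psi(x)$ \cite[Theorem 2.1.1]{NN}.
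\item[(F4)] The ellipsoid method minimizes a convex function over an ellipsoid, to within $\omega$ times the length of its range, with $O(n^2\log(2/\omega))$ first-order evaluations \cite{NY}.
\item[(F5)] If $V$ is convex and $\Lambda$-Lipschitz, a point within total variation distance $\omega$ of $\nu_V$ can be generated with $(n\log(\Lambda+2)/\omega)^{O(1)}$ first-order evaluations of $V$ and arithmetic operations \cite{LV06,LV07}. The starting point these samplers need is supplied by (F4), and the roundness bound by Lemma \ref{lem:round} below.
\end{enumerate}

Our first lemma says what the largest residual in a sample of points certifies. Write $E_V=\{x:\|x-z_V\|_{\Sigma_V}\le1/10\}$.

\begin{lemma}\label{lem:max}
If $\phi:\R^n\to\R$ is convex and $X_1,\dots,X_\beta\sim\nu_V$ are independent, then
\[
\Prob\Big(\max_{j\le\beta}\phi(X_j)<\max_{E_V}\phi\Big)\le(3/4)^\beta .
\]
Moreover $E_V\subset B$, and $V\le\min_BV+4n$ on $E_V$.
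\end{lemma}
\begin{proof}
Let $x$ maximize $\phi$ on $E_V$ and let $g\in\partial\phi(x)$. Then $\phi\ge\phi(x)$ on the set $\{y:g^T(y-x)\ge0\}$. If $g=0$ this set is $\R^n$. Otherwise $g^Tx$ is within $1/10$ of a standard deviation of the mean of $g^TX_1$, so by (F1) the set has measure at least $1/e-1/10>1/4$. This proves the inequality.

Taking $\beta=1$ and $\phi(x)=\|x\|$ shows that $E_V\subset B$. Taking $\phi=V-\min_BV$, which is nonnegative on $B$, gives $\frac14\max_{E_V}\phi\le\E\phi(X_1)\le n$ by (F2).
\end{proof}

\begin{lemma}\label{lem:tilt}
Let $V'(x)=(1+t)V(x)-u^Tx$ with $t\ge0$, and write $\Sigma=\Sigma_V$. If $t\sqrt{n+1}+\|u\|_\Sigma^*\le\rho<1$, then
\[
(1-\rho)^2\Sigma\preceq\Sigma_{V'}\preceq(1-\rho)^{-2}\Sigma,
\qquad
\|z_{V'}-z_V-\Sigma u\|_\Sigma\le t\sqrt{n+1}+\frac{\rho^2}{1-\rho}.
\]
\end{lemma}
\begin{proof}
Let $(X,T)$ have density proportional to $e^{-y}$ on the convex set $\{(x,y):x\in B,\ y\ge V(x)\}$. Then $X\sim\nu_V$, and $T-V(X)$ is an independent standard exponential variable. Hence $\operatorname{Var}T\le n+1$ by (F2).

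Define $\Psi(b)=\log\E\exp(b^T(X,T))$ for $b_{n+1}<1$. Its gradient, Hessian and third derivative are the mean, covariance and third central moment of the law of $(X,T)$ tilted by $b$. That law is log-concave, so $\Psi$ satisfies the hypothesis of (F3) by (F1).

Take $b=(u,-t)$, for which the tilted law of $X$ is $\nu_{V'}$. With $\Xi=\nabla^2\Psi(0)$ we have $b^T\Xi b=\operatorname{Var}(u^TX-tT)\le\rho^2$. Therefore
\[
(1-r\rho)^2\,\Xi\preceq\nabla^2\Psi(rb)\preceq(1-r\rho)^{-2}\,\Xi\qquad(0\le r\le1).
\]
The upper left $n\times n$ blocks at $r=1$ give the first claim. Integrating over $r$ gives, for every $a$,
\[
\big|a^T\big(\nabla\Psi(b)-\nabla\Psi(0)-\Xi b\big)\big|
\le(a^T\Xi a)^{1/2}\rho\int_0^1\big((1-r\rho)^{-2}-1\big)\,dr
=(a^T\Xi a)^{1/2}\frac{\rho^2}{1-\rho}.
\]
For $a=(a_0,0)$ we have $(a^T\Xi a)^{1/2}=\|a_0\|_\Sigma^*$ and $a^T\Xi b=a_0^T\Sigma u-t\operatorname{Cov}(a_0^TX,T)$. The covariance is at most $\|a_0\|_\Sigma^*\sqrt{n+1}$ in absolute value. Maximizing over $\|a_0\|_\Sigma^*\le1$ gives the second claim.
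\end{proof}

\begin{lemma}\label{lem:round}
If $V$ is $\Lambda$-Lipschitz, then $\Sigma_V\succeq(20(n+\Lambda))^{-2}I$.
\end{lemma}
\begin{proof}
Let $a=1/(2(n+\Lambda))$ and $X\sim\nu_V$. The substitution $x\mapsto(1-a)x$ gives $\Prob(\|X\|\le1-a)\ge(1-a)^ne^{-a\Lambda}\ge1/2$. Fix a unit vector $v$ and condition on the line through $X$ in direction $v$. With probability at least $1/2$, this line meets $B$ in a chord of length at least $2a$. On such a chord the conditional density is at most $e^{a\Lambda}/a\le2/a$, so the conditional variance is at least $a^2/48$. Hence $\operatorname{Var}(v^TX)\ge a^2/96$.
\end{proof}

We now fix the parameters. The values taken by $\theta$ form a deterministic list of length $N=O(\sqrt n\log(n/\eps))$, and all of them satisfy $\theta m\le10n/\eps$. Let $\Gamma=\gamma\mathbb Z^n\cap B$, where $\gamma=\eta\eps/(500n^{3/2})$. Rounding coordinates toward zero maps $B$ into $\Gamma$ and moves each point by at most $\gamma\sqrt n$. Also $\log|\Gamma|=O(nL)$. Set
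\begin{gather*}
p=m^{-1/5},\qquad \tau=m^{-3/5},\qquad \beta=\lceil4\log(100mN)\rceil,\qquad D=500\,nN\beta,\\
k=\big\lceil4D/\tau+4\log(100N|\Gamma|^2)\big\rceil,\qquad q=\lceil2\beta k/p\rceil,\qquad s=\lceil C_0\,m^{4/5}nL\rceil,
\end{gather*}
where $C_0$ is a large absolute constant. Both $q$ and $s$ are at most $m^{4/5}(nL)^{O(1)}$.

The next lemma transfers a bound on the sampled residuals to all but a few of the others. It holds at all points simultaneously, because the points visited by the method depend on $R$.

\begin{lemma}\label{lem:sample}
With probability at least $0.98$, the set $R$ has at most $100m^{4/5}$ elements and has the following property. For every $\theta$ in the list, every anchor $w\in\Gamma$ and every $x\in B$,
\[
\sum_{i\in R}e_i(x)\le D\quad\Longrightarrow\quad\#\{i:e_i(x)>\tau\}\le2k/p .
\]
\end{lemma}
\begin{proof}
By Markov's inequality the size bound fails with probability at most $1/100$. For $\theta$ in the list and $w,x'\in\Gamma$, the set $A=\{i:e_i(x')>\tau/2\}$ does not depend on $R$. If $|A|\ge2k/p$, Chernoff's bound gives $\Prob(|A\cap R|\le k)\le e^{-k/4}$. There are at most $N|\Gamma|^2$ such sets. So with probability at least $0.99$, every one of them with $|A\cap R|\le k$ has $|A|<2k/p$.

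Now let $x\in B$ satisfy the hypothesis, and let $x'$ be its rounding. Then $|e_i(x)-e_i(x')|\le2\theta\gamma\sqrt n\le\tau/4$ for all $i$. Each $i\in A\cap R$ has $e_i(x)>\tau/4$, so $|A\cap R|\le4D/\tau\le k$. Each $i$ with $e_i(x)>\tau$ lies in $A$, and the claim follows.
\end{proof}

From here on, $V(x)=\theta G(x)-\lambda^Tx$, $z=z_V$ and $\Sigma=\Sigma_V$ refer to the current round. Call $(\theta,\lambda)$ \emph{centered} if there are $y\in\R^n$ and $\xi\in-\theta\,\partial H(y)$ with
\begin{equation}\label{eq:centered}
\|y-z\|_\Sigma+\|\xi-\lambda\|_\Sigma^*\le1/100 .
\end{equation}
Call a round \emph{accurate} if
\begin{gather}
\|w-z\|_\Sigma\le\eta,\qquad(1-\eta)\Sigma\preceq\hS\preceq(1+\eta)\Sigma,\label{eq:moments}\\
|M(x)-\theta H(x)|\le\eta^2\quad\text{for all }x\in\hE.\label{eq:model}
\end{gather}
Under \eqref{eq:moments}, the norms defined by $\Sigma$ and $\hS$ differ by a factor of at most $1+\eta$, and $\hE\subset E_V$.

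\begin{lemma}\label{lem:accurate}
Let $R$ be as in Lemma \ref{lem:sample}, and suppose a round starts from a centered pair. Then $V$ is $(13n/\eps)$-Lipschitz. If the samples of $\nu_V$ are exact and Step 1 uses $O(n^2N)$ of them, the round is accurate with probability at least $1-4/(100N)$.
\end{lemma}
\begin{proof}
The function $\theta G(x)-\xi^Tx$ is $\theta m$-Lipschitz. Apply Lemma \ref{lem:round} to it, and compare it with $V$ by Lemma \ref{lem:tilt} with $t=0$ and $\rho=1/100$. This gives $\Sigma\succeq\sigma^2I$ with $\sigma=\eps/(250n)$. Thus $\|\xi-\lambda\|\le1/(100\sigma)$, and the Lipschitz bound follows.

We list four events, each of which fails with probability at most $1/(100N)$.

First, let $\hS$ be the empirical covariance and $w$ the rounded empirical mean. In coordinates where $\Sigma=I$, the fourth moment bound in (F1) and Chebyshev's inequality show that $O(n^2N)$ samples estimate both moments to within $\eta/2$. Rounding adds at most $\gamma\sqrt n/\sigma=\eta/2$ to the error of the mean. So \eqref{eq:moments} holds.

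Second, the points $X_j$ are independent of $w$. By Lemma \ref{lem:max} and the choice of $\beta$, the score of every index $i$ is at least $\max_{E_V}e_i$.

Third, put $v=\theta\sum_{i\in R}g_i(w)-\lambda\in\partial V(w)$. Then $\sum_{i\in R}e_i(x)=V(x)-V(w)-v^T(x-w)$, and so
\[
\E\sum_{i\in R}e_i(X_j)=\E V(X_j)-V(w)+v^T(w-z)\le n+V(2w-z)-V(w)\le5n .
\]
Here we used (F2), the subgradient inequality, and Lemma \ref{lem:max} at the point $2w-z\in E_V$. By Markov's inequality, $\sum_{i\in R}e_i(X_j)\le D$ for all $j\le\beta$. Lemma \ref{lem:sample} then shows that at most $2\beta k/p\le q$ indices have a score above $\tau$. Together with the second event, this gives
\[
0\le e_i\le\tau\ \text{ on }\hE\qquad\text{for all }i\notin R\cup S .
\]

Fourth, for a fixed $x\in\hE$ the value $M(x)$ has mean $\theta H(x)$ over the choice of $I_1,\dots,I_s$. By Hoeffding's inequality it deviates by more than $\eta^2/2$ with probability at most $2\exp(-s\eta^4/(2m^2\tau^2))$, and $m^2\tau^2=m^{4/5}$. The function $M-\theta H$ is $4\theta m$-Lipschitz. The set $\hE\subset B$ has a net of mesh $\eta^2\eps/(80n)$ with $e^{O(nL)}$ points. For large $C_0$, a union bound over the net gives \eqref{eq:model}.
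\end{proof}

The last lemma is deterministic. It uses nothing about $H$ except convexity, which is why the functions outside $R$ need no barrier.

\begin{lemma}\label{lem:step}
Suppose an accurate round starts from a centered pair. Then the updated pair in Step 5 is centered, $\hat x\in B$, and
\[
\sum_{i=1}^mf_i(\hat x)\le\min_{x\in B}\sum_{i=1}^mf_i(x)+\frac{5n}{\theta}.
\]
\end{lemma}
\begin{proof}
Let $y^+$ minimize $Q(x)=\theta H(x)+\lambda^Tx+\frac12\|x-w\|_{\hS}^2$ over $\R^n$. Then
\[
\xi^+:=\lambda+\hS^{-1}(y^+-w)\in-\theta\,\partial H(y^+).
\]
Let $y,\xi$ be as in \eqref{eq:centered}. Monotonicity of $\partial H$ gives $(\xi^+-\xi)^T(y^+-y)\le0$. With $d=y^+-w$, $a=y-w$ and $b=\hS(\xi-\lambda)$, this reads $(d-b)^T\hS^{-1}(d-a)\le0$. So $d$ lies in the $\|\cdot\|_{\hS}$-ball that has the segment $[a,b]$ as a diameter. Hence
\[
\|y^+-w\|_{\hS}\le\|a\|_{\hS}+\|b\|_{\hS}\le(1+\eta)(0.01+\eta)\le0.0102 .
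\]
In particular $y^+\in\hE$, so \eqref{eq:model} and Step 4 give $Q(\hat x)\le Q(y^+)+3\eta^2$.

Put $U(x)=\theta H(x)+(\xi^+)^Tx$. This function is minimized at $y^+$, and $Q(x)-Q(y^+)=U(x)-U(y^+)+\frac12\|x-y^+\|_{\hS}^2$. Therefore
\begin{equation}\label{eq:close}
U(\hat x)\le\min_{\R^n}U+3\eta^2,\qquad\|\hat x-y^+\|_{\hS}\le\sqrt6\,\eta .
\end{equation}

We check that the updated pair $(\theta',\lambda')$ is centered. Let $u=\hS^{-1}(\hat x-w)$, so that $\|u\|_\Sigma^*\le0.0105$. The new potential is $V'(x)=(1+h)V(x)-(1+h)u^Tx$. Lemma \ref{lem:tilt} applies with $t=h$ and $\rho=0.011$, and gives
\[
\|z_{V'}-z-(1+h)\Sigma u\|_\Sigma\le2.3\eta .
\]
We also have $\|(1+h)\Sigma u-\hS u\|_\Sigma\le(h+\eta)\|u\|_\Sigma^*\le0.1\eta$. Since $\hS u=\hat x-w$,
\[
\|z_{V'}-y^+\|_\Sigma\le2.4\eta+\|z-w\|_\Sigma+\|\hat x-y^+\|_\Sigma\le6\eta .
\]
The vector $\xi'=(1+h)\xi^+$ lies in $-\theta'\partial H(y^+)$. It satisfies $\lambda'-\xi'=(1+h)\hS^{-1}(\hat x-y^+)$, so $\|\xi'-\lambda'\|_\Sigma^*\le3\eta$. Passing from $\Sigma$ to $\Sigma_{V'}$ increases both norms by a factor of at most $1/(1-\rho)$. Their sum is then below $10\eta<1/100$, so $y^+$ and $\xi'$ satisfy \eqref{eq:centered} for the new pair.

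It remains to bound the objective. Let $V^+(x)=\theta G(x)-(\xi^+)^Tx$. Since $\|\xi^+-\lambda\|_\Sigma^*\le0.011$, Lemma \ref{lem:tilt} with $t=0$ gives $\|z_{V^+}-z\|_\Sigma\le0.012$. Also $\|\hat x-z\|_\Sigma\le0.011$, so $\hat x\in E_{V^+}$. By Lemma \ref{lem:max}, $\hat x\in B$ and $V^+(\hat x)\le\min_BV^++4n$. Add the first inequality of \eqref{eq:close} and use $U+V^+=\theta\sum_if_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Consider (Sum). The initial pair is centered: take $y=z$ and any $\xi\in-\theta\,\partial H(z)$, and use $\|\xi\|\le\theta m=1/100$ and $\Sigma\preceq I$. With exact samples, Lemmas \ref{lem:sample}, \ref{lem:accurate} and \ref{lem:step} show by induction that, with probability at least $0.94$, every round starts from a centered pair and is accurate. In the last round $5n/(m\theta)\le\eps$, so $\hat x$ is an $\eps$-solution.

The method draws $(nL)^{O(1)}$ points in all. We generate them by (F5) with $\Lambda=13n/\eps$, choosing $\omega$ so that the errors sum to at most $1/100$. The success probability is then at least $0.93$. We abort any run that exceeds the budget computed next.

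Step 2 makes $(\beta+1)m$ calls to compute the scores. An evaluation of $V$ costs $|R|\le100m^{4/5}$ calls. An evaluation of $M$ costs at most $q+s$ calls, because its affine part is known from Step 2. The objective of Step 4 varies by $O(n/\eps)$ on $\hE$, so (F4) needs $O(n^2L)$ evaluations. The total number of calls is
\[
N(\beta+1)m+m^{4/5}(nL)^{O(1)} .
\]
Since $m^{4/5}A\le m+A^5$ for all $A\ge0$, this is the stated bound. Every step takes polynomially many arithmetic operations.

For (Max), write $F=\max_if_i$. Spend $m$ calls to find $F(0)$ and subtract it from every $f_i$, so that $|F|\le1$ on $B$. Define
\[
\Phi(x,t)=\sum_{i=1}^m\phi_i(x,t),\qquad
\phi_i(x,t)=\frac{t+(\|x\|-1)^+}{m}+(f_i(x)-t)^+ .
\]
If $\pi(x)$ is the projection of $x$ onto $B$, then $\Phi(x,t)\ge F(x)+(\|x\|-1)^+\ge F(\pi(x))$. If $x^*$ solves (Max), then $\Phi(x^*,F(x^*))=F(x^*)$, and $(x^*,F(x^*))$ has norm at most $2$. The functions $y\mapsto\phi_i(2y)/6$ are convex and $1$-Lipschitz on $\R^{n+1}$, and a call to one of them costs one call to $f_i$. We solve (Sum) for these functions with accuracy $\eps/(6m)$, write twice the output as $(x,t)$, and return $\pi(x)$.
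\end{proof}

\section{Proof of Theorem \ref{thm:lower}}

We hide a chain of $K$ directions so that each link is carried by one unknown function and is invisible until the previous link has been found. Set
\[
\delta=\sqrt{12\ell/n},\qquad\kappa=\frac1{4\delta},\qquad
K=\Big\lfloor\min\Big\{\frac{\log(1/\eps)}{32\delta},\ \frac1{4\delta^2}\Big\}\Big\rfloor .
\]
The hypotheses give $\delta\le1/4$ and $1\le K\le n/2$. We show that $mK/20$ calls are not enough, which proves the theorem.

Let $v_1,\dots,v_K$ be a uniformly random orthonormal family in $\R^n$. Independently, let $i_1,\dots,i_K$ be independent uniform indices in $\{1,\dots,m\}$. For $x\in\R^n$ write $x_l=v_l^Tx$ when $1\le l\le K$, and adopt the conventions $x_0=1$ and $x_{K+1}=0$. Define
\begin{align*}
W_j(x)&=\max\{g^Tx:\ \|g\|\le1,\ |g^Tv_l|\le\delta\text{ for }1\le l\le j\}&&(0\le j\le K),\\
c_l(x)&=\delta\sum_{r=1}^{l-1}x_r+\kappa(x_{l-1}-x_l)&&(1\le l\le K+1).
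\end{align*}
With $W=W_K$, let
\[
\psi_i(x)=\max\big(\{W(x)\}\cup\{c_l(x):l\le K,\ i_l=i\}\big).
\]
These functions are convex and $(1/\delta)$-Lipschitz. If $W$ attains the maximum, the oracle for $\psi_i$ returns the least-norm subgradient of $W$. Otherwise it returns the gradient of the maximizing $c_l$ with the smallest $l$.

Let $P_j$ be the orthogonal projection onto the complement of $\operatorname{span}(v_1,\dots,v_j)$. Call $x$ \emph{$j$-blind} if $|x_l|\le\delta\|P_jx\|$ for all $j<l\le K$.

\begin{lemma}\label{lem:blind}
If $x$ is $j$-blind, then $W$ and $W_j$ have the same value and the same least-norm subgradient at $x$. Moreover $c_l(x)\le W(x)$ for $j+2\le l\le K+1$.
\end{lemma}
\begin{proof}
Let $b=\|P_jx\|$, and let $e=P_jx/b$, with $e=0$ if $b=0$. The subgradients of $W_j$ at $x$ are the maximizers in its definition. Projecting a maximizer onto $\operatorname{span}(v_1,\dots,v_j,e)$ gives another maximizer, so the least-norm one, $g$, lies in this span. For $l>j$ it follows that $|g^Tv_l|\le|e^Tv_l|\le\delta$. Thus $g$ is feasible for $W$, whose feasible set is contained in that of $W_j$. This proves the first claim.

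Since $K\delta^2\le1/4$, the vector $\delta(v_1+\dots+v_j)+\frac34e$ is feasible for $W_j$. Hence, for $l\ge j+2$,
\[
c_l(x)\le\delta\sum_{r=1}^jx_r+K\delta^2b+2\kappa\delta b\le\delta\sum_{r=1}^jx_r+\tfrac34b\le W_j(x)=W(x).\qedhere
\]
\end{proof}

Let $\alpha\in(0,1)$ solve $(1-\alpha)^2=4\delta^2\alpha$, and put $t^*=\delta\alpha/(1-\alpha)$. Note that $\alpha\ge1-2\delta\ge e^{-4\delta}$.

\begin{lemma}\label{lem:gap}
Some point $x^*$ with $\|x^*\|\le\sqrt K$ satisfies $\max_i\psi_i(x^*)\le t^*$. Every $(K-1)$-blind point $x$ satisfies $\max_i\psi_i(x)\ge t^*+\frac12e^{-16\delta K}$.
\end{lemma}
\begin{proof}
The equation for $\alpha$ says that $\kappa(1-\alpha)^2=\delta\alpha$. It gives
\begin{equation}\label{eq:geo}
\delta\sum_{r=1}^{l-1}\alpha^r+\kappa(\alpha^{l-1}-\alpha^l)=t^*\qquad(l\ge1).
\end{equation}
So $x^*=\sum_{l=1}^K\alpha^lv_l$ has $c_l(x^*)=t^*$ for $l\le K$, and $W(x^*)\le\delta\sum_{l=1}^K\alpha^l\le t^*$.

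Now let $x$ be $(K-1)$-blind, and let $\zeta>0$ satisfy $\max_i\psi_i(x)\le t^*+\zeta$. Then $c_l(x)\le t^*+\zeta$ for all $l\le K+1$, where the case $l=K+1$ comes from Lemma \ref{lem:blind}. Put $d_l=x_l-\alpha^l$. Subtracting \eqref{eq:geo} gives
\[
d_l\ge d_{l-1}+\frac{(1-\alpha)^2}{\alpha}\sum_{r=1}^{l-1}d_r-\frac\zeta\kappa\qquad(1\le l\le K+1).
\]
We claim that $d_l\ge-a\alpha^{-l}$, where $a=\zeta\alpha/(\kappa(1-\alpha))$. This holds for $d_0=0$. If it holds below $l$, then
\[
d_l\ge-a\alpha^{1-l}-\frac{a(1-\alpha)}{\alpha}(\alpha^{1-l}-1)-\frac\zeta\kappa=-a\alpha^{-l}.
\]
Since $d_{K+1}=-\alpha^{K+1}$, we obtain $a\ge\alpha^{2K+2}$. Using $\kappa(1-\alpha)=\sqrt\alpha/2$, this becomes $\zeta\ge\frac12\alpha^{2K+3/2}\ge\frac12e^{-16\delta K}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
The instance is
\[
f_i(x)=\frac{\delta}{\sqrt K}\big(\psi_i(\sqrt K\,x)-t^*\big)^+ .
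\]
Its oracle returns the zero subgradient where $f_i$ vanishes, and otherwise rescales the answer for $\psi_i$. These functions are convex, nonnegative and $1$-Lipschitz. By Lemma \ref{lem:gap} both problems have optimal value $0$. Blindness is invariant under scaling, so at a $(K-1)$-blind point both objectives are at least
\[
\frac{\delta e^{-16\delta K}}{2m\sqrt K}\ge\frac{\delta^2}{m}\sqrt\eps>\frac{\sqrt\eps}{mn}\ge\eps .
\]
It therefore suffices to show that an algorithm making at most $mK/20$ calls outputs a $(K-1)$-blind point with probability above $1/3$. We fix its random bits, and regard its calls as calls to the $\psi_i$.

Run the algorithm against a simulated oracle that keeps a level $j$, initially $0$. At level $j$, a call $(i,x)$ is answered by the rule above for the function
\[
\max\big(\{W_j\}\cup\{c_l:l\le j+1,\ i_l=i\}\big).
\]
If $i=i_{j+1}$, the level then rises by one. The simulation is halted if the level reaches $K$. By Lemma \ref{lem:blind}, the simulated answer is the true one whenever $x$ is $j$-blind.

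Call a level \emph{fast} if it is left after at most $m/10$ calls. When level $j$ is entered, $i_{j+1}$ is uniform and independent of the history. The answers do not depend on it until it is queried. So each level is fast with probability at most $1/10$. Reaching level $K$ within $mK/20$ calls requires at least $K/2$ fast levels, and by Markov's inequality this has probability at most $1/5$.

Whether a given call is made at level $j$, and if so at which point, is determined by $v_1,\dots,v_j$ and the indices. Given these, each $v_l$ with $l>j$ is uniform on the unit sphere of a subspace of dimension at least $n/2$. By the standard bound on spherical caps \cite[Lemma 2.2]{Ba}, the point fails to be $j$-blind with probability at most $2Ke^{-n\delta^2/4}=2K(mn)^{-3}$. If the simulation is not halted, its output is determined by $v_1,\dots,v_{K-1}$ and the indices. So the same bound applies to the event that the output is not $(K-1)$-blind. There are at most $mK$ points to consider, and the total failure probability is at most $2mK^2(mn)^{-3}<1/10$.

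Thus, with probability at least $7/10$, the true run coincides with the simulated one and ends at a $(K-1)$-blind point. Averaging over the random bits and the instance, some instance has success probability at most $3/10$.
\end{proof}

\section{Remarks about the selection of parameters}

\subsection{Choice of $\beta$}
As in SKM, a larger $\beta$ makes a round more expensive and its maximum more informative. Here the information saturates quickly. By Lemma \ref{lem:max}, each sampled point exposes a large residual with constant probability, so $\beta=O(\log(mN))$ serves all functions in all rounds. Convexity and log-concavity are what allow so few points to certify an $n$-dimensional ellipsoid. This choice accounts for the factor $\log(mnL)$ in Theorem \ref{thm:upper}.

\subsection{Choice of $p$, $q$ and $s$}
Ignoring powers of $nL$, the three working sets have sizes $pm$, $1/(p\tau)$ and $m^2\tau^2$. They are equal when $p=m^{-1/5}$ and $\tau=m^{-3/5}$. Both kinds of selection are needed in our argument. Uniform sampling alone can miss a single function with a very large residual, and the instance of Theorem \ref{thm:lower} is built from such functions. Keeping only the largest residuals would drop the small ones, whose sum can be far above the tolerance in \eqref{eq:model}.

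\subsection{Concluding remarks}
Theorem \ref{thm:upper} also applies to a sum of $m$ submodular functions on $n$ elements, with integer values bounded by $U$ in absolute value. Take their Lov\'asz extensions, add $2U\sqrt n$ times the distance to $[0,1]^n$ to each, and rescale. A subgradient costs $O(n)$ evaluations. After projection onto the cube, a point with total error below $1$ has an exact minimizer among its level sets. This gives $O(mn^{3/2}\log^2(mnU))+(n\log(mU))^{O(1)}$ evaluations of individual summands, compared with $O(mn^2\log(mnU))$ for cutting planes \cite{LSW}.

Our results leave three things open. The exponent in the additive term $(nL)^{O(1)}$ is large and we have not optimized it, so the complexity is settled only when $m$ exceeds a fixed power of $n$. For the same reason we make no claim about practical performance. Next, the bounds differ by a factor $\log^{3/2}(mn)$, and they separate further once $\log(1/\eps)$ exceeds $\sqrt{n/\ell}$. Finally, we do not know whether a deterministic algorithm can improve on Proposition \ref{prop:cut}.

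\end{document}
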